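# Every graph has a total coloring with Δ + 4 colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Total Coloring Conjecture of Behzad and Vizing asserts that every simple graph of maximum degree $\Delta$ has a total coloring with $\Delta+2$ colors. Molloy and Reed proved in 1998 that $\Delta+10^{26}$ colors suffice when $\Delta$ is large. We prove that $\Delta+4$ colors suffice for every simple graph. More strongly, in any loopless multigraph $G$, every proper vertex coloring from a palette of at least $\chi'(G)+3$ colors extends to a total coloring from the same palette. This extension theorem is within one color of best possible. The proof is elementary and gives a deterministic polynomial-time algorithm.

## 1. Introduction

Multigraphs are finite and loopless. A *total coloring* assigns colors to vertices and edges so that adjacent vertices, adjacent edges, and an edge and either of its ends receive different colors. We write $\chi$, $\chi'$ and $\chi''$ for the chromatic number, the chromatic index and the total chromatic number. We write $\Delta$ for the maximum degree and $[k]=\{1,\dots,k\}$.

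Clearly $\chi''\ge\Delta+1$. The Total Coloring Conjecture of Behzad [2] and Vizing [15] states that $\chi''\le\Delta+2$ for every simple graph.

### Previous results

The conjecture holds for $\Delta\le5$, the last of these cases being due to Kostochka [7]. It holds for planar graphs with $\Delta\ge7$, the last case being due to Sanders and Zhao [12]. Recently Zhu [17] proved it for maximal planar graphs with $\Delta=6$. Wu and Peng have reported a proof for all 4-colorable graphs with $\Delta\le 6$, which completes the planar case (see [16]). The weaker bound $\Delta+3$ is known for 5-colorable graphs [1].

For arbitrary simple graphs, the principal bounds are the following.

| Bound on $\chi''$ | Range | Source |
|---|---|---|
| $\chi'+2\lceil\sqrt{\chi}\,\rceil$ | all graphs | Hind [5] |
| $\chi'+\lfloor\chi/3\rfloor+2$ | all graphs | Sánchez-Arroyo [11] |
| $\chi'+O(\log n/\log\log n)$ | $n$ vertices | McDiarmid and Reed [8] |
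| $\Delta+O(\log^8\Delta)$ | large $\Delta$ | Hind, Molloy and Reed [6] |
| $\Delta+10^{26}$ | large $\Delta$ | Molloy and Reed [9] |

To my knowledge, the last is the best bound of the form $\Delta+O(1)$ with a published proof. That proof is a long probabilistic argument, in which the constant was not optimized, and it constructs a special vertex coloring.

Our starting point is Schreib's proof [13] of the Borowiecki–Broere conjecture. He shows that *every* proper 4-coloring of a planar graph extends to a generalized total coloring, in which the edge color classes are forests. We consider the same extension problem for ordinary total colorings of arbitrary graphs. Here the known general bound comes from list edge coloring and requires $\Delta+O(\sqrt\Delta\log^4\Delta)$ colors [10]. For bipartite multigraphs, Galvin's theorem [4] shows that $\Delta+2$ colors suffice.

### New results

**Theorem 1.** *Let $G$ be a multigraph, let $k\ge\chi'(G)+3$, and let $\varphi:V(G)\to[k]$ be any function. Then $G$ has a proper edge coloring $\psi:E(G)\to[k]$ such that $\psi(e)\ne\varphi(v)$ whenever $v$ is an end of $e$.*

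*In particular, every proper vertex coloring with colors in $[k]$ extends to a total coloring with colors in $[k]$.*

**Corollary 2.** *Every multigraph satisfies $\chi''\le\chi'+3$. Every simple graph satisfies*
$$\chi''\le\Delta+4,$$
*and a total $(\Delta+4)$-coloring can be found in deterministic polynomial time.*

In particular, $\chi''\le\Delta+3$ whenever $\chi'=\Delta$. We do not prove the Total Coloring Conjecture itself. Its extension form is in fact false: Proposition 6 shows that a prescribed vertex coloring of a simple graph can require $\Delta+3$ colors.

### The idea

As in [8, 9], we start from a proper edge coloring, reject edges that conflict with the vertex coloring, and give the rejected edges new colors. The difficulty is that many rejected edges may meet at one vertex.

We treat the colors one at a time and keep the rejected edges in a *buffer*. Edges rejected from earlier colors may be used to repair the current color. Each buffer edge is owned by one of its ends, whose color has already been treated, and no vertex owns two edges. A vertex at which the buffer is full then has two edges available for a repair. A single bipartition chooses one of the two at every such vertex, in a way that makes the repairs terminate. The final buffer needs only three colors.

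## 2. The exchange lemma

Fix a multigraph $G$ with vertex set $V$. For a set $R$ of edges, let $d_R(v)$ be the number of edges of $R$ incident with $v$. A matching *covers* the ends of its edges. For $P\subseteq V$, put
$$b_P(v)=\begin{cases}3,&v\in P,\\ 2,&v\notin P.\end{cases}$$

**Definition.** A set $R\subseteq E(G)$ is a *$P$-buffer* if:

- **(B1)** $d_R(v)\le b_P(v)$ for every $v\in V$;
- **(B2)** each edge of $R$ can be assigned one of its ends, called its *owner*, so that all owners lie in $P$ and distinct edges have distinct owners.

**Lemma 3.** *Let $P$ and $Y$ be disjoint subsets of $V$. Let $R$ be a $P$-buffer, and let $M$ be a matching with $M\cap R=\varnothing$. Then $R\cup M$ can be partitioned into a matching $M'$ that covers no vertex of $Y$ and a $(P\cup Y)$-buffer $R'$.*

**Proof.** Fix owners as in (B2), and direct each edge of $R$ away from its owner. Every vertex is the tail of at most one arc, and all tails lie in $P$. Define
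$$M_0=\{e\in M: e\text{ has no end in }Y\},$$
$$S=\{u\in V\setminus Y:\ M\text{ covers }u\text{ and }d_R(u)=b_P(u)\}.$$
We will modify $M_0$ until it covers $S$.

### Step 1. Choosing one arc into each vertex of $S$

Every $u\in S$ is the head of at least two arcs. Indeed, if $u\in P$, it has degree three in $R$ and at most one outgoing arc. If $u\notin P$, it has degree two and no outgoing arc.

For each $u\in S$, choose two arcs with head $u$, and let $L(u)$ be the set of their tails. Since no vertex is the tail of two arcs, the sets $L(u)$ have size two and are pairwise disjoint. They form an auxiliary matching $L$ on $V$, whose pairs need not be edges of $G$.

The directed cycles of $R$ are pairwise vertex-disjoint, because all outdegrees are at most one. Each has length at least two, because $G$ is loopless. From each directed cycle that has no vertex covered by $M_0$, choose one edge. Let $K$ consist of these edges together with $M_0$. Then $K$ is a matching.

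The union of two matchings is bipartite. Hence we can color $V$ red and blue so that every edge of $K$ and every pair of $L$ has one vertex of each color. For $u\in S$, let $t(u)$ be the red vertex of $L(u)$, and let $a(u)$ be the arc from $t(u)$ to $u$. These choices have three properties.

- **(i)** The map $t:S\to P$ is injective, and no arc $a(u)$ has an end in $Y$.
- **(ii)** No edge of $M_0$ has both ends in $t(S)$.
- **(iii)** If $F\subseteq S$ is nonempty and $M_0$ covers no vertex of $F$, then $F\setminus t(F)\ne\varnothing$.

Property (i) holds because the sets $L(u)$ are disjoint and $Y$ is disjoint from $P\cup S$. Property (ii) holds because $M_0\subseteq K$ and all vertices of $t(S)$ are red.

For (iii), suppose that $F\subseteq t(F)$. Then $t$ permutes $F$, so the arcs $a(u)$ with $u\in F$ contain a directed cycle with all its vertices in $F$. These vertices are all red, and none is covered by $M_0$. By construction, one edge of this cycle belongs to $K$ and so has a blue end. This is a contradiction.

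### Step 2. Repairing the matching

Start with $N_0=M_0$. Suppose that matchings $N_0,\dots,N_j$ have been defined. If $N_j$ covers $S$, stop. Otherwise perform *move $j$*, as follows. Let
$$F_j=\{u\in S:\ u\text{ is covered by none of }N_0,\dots,N_j\}.$$

- If $F_j\neq\varnothing$, choose $u_j\in F_j\setminus t(F_j)$. This is possible by (iii).
- If $F_j=\varnothing$, choose any $u_j\in S$ not covered by $N_j$.

Obtain $N_{j+1}$ from $N_j$ by deleting the edge covering $t(u_j)$, if there is one, and adding $a(u_j)$.

In both cases $u_j$ is not covered by $N_j$, so $N_{j+1}$ is a matching. By (i), none of these matchings covers a vertex of $Y$. Note also that $F_0\supseteq F_1\supseteq\cdots$.

### Step 3. No vertex is chosen twice

Suppose otherwise, and let $r$ be least such that $u_r=u_i$ for some $i<r$. Then $u_0,\dots,u_{r-1}$ are distinct. By (i), so are $t(u_0),\dots,t(u_{r-1})$. We make two observations.

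**(A)** *If $p<r$ and $a(u_p)\notin N_r$, then $u_p=t(u_q)$ for some $q$ with $p<q<r$.*

The arc $a(u_p)$ belongs to $N_{p+1}$, so it is deleted in some move $q$ with $p<q<r$. Thus $t(u_q)$ is one of its ends, $t(u_p)$ or $u_p$. Since $t(u_q)\neq t(u_p)$, this proves (A).

**(B)** *If $p<q<r$ and $u_p=t(u_q)$, then $u_p\in F_p$.*

For every $s<p$ we have $u_s\ne u_p$ and $t(u_s)\ne t(u_q)=u_p$. So no arc added before move $p$ is incident with $u_p$. If $u_p\notin F_p$, it follows that $u_p$ is an end of some edge $e\in M_0$. Since $N_p$ does not cover $u_p$, the edge $e$ was deleted in some move $s<p$. Hence $t(u_s)$ is an end of $e$, and it differs from $u_p$. The two ends of $e$ are therefore $t(u_s)$ and $t(u_q)$, contrary to (ii). This proves (B).

Now $N_r$ does not cover $u_r=u_i$, so $a(u_i)\notin N_r$. By (A), there is $j$ with $i<j<r$ and
$$u_i=t(u_j).$$
The arc $a(u_j)$ is also incident with $u_i$, so $a(u_j)\notin N_r$. Applying (A) and then (B) with $p=j$ gives
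$$u_j\in F_j\subseteq F_i.$$
Thus $F_i\neq\varnothing$ and $u_i\in t(F_i)$. This contradicts the choice of $u_i$.

The process therefore stops after $m\le|S|$ moves. Put
$$M'=N_m,\qquad R'=(R\cup M)\setminus M'.$$
Then $M'\subseteq R\cup M$ is a matching that covers $S$ and covers no vertex of $Y$.

### Step 4. The remainder is a buffer

We first check (B1) for $P\cup Y$. There are three cases.

- If $v\in Y$, then $v\notin P$, so $d_{R'}(v)\le d_R(v)+1\le3$.
- If $v\in S$, then both $M$ and $M'$ cover $v$, so $d_{R'}(v)=d_R(v)=b_P(v)$.
- If $v\notin S\cup Y$, then either $M$ does not cover $v$ or $d_R(v)<b_P(v)$. In both cases $d_{R'}(v)\le d_{R\cup M}(v)\le b_P(v)$.

For (B2), we maintain distinct owners in $P\cup Y$ for the edges of $(R\cup M)\setminus N_j$. Initially each edge of $R$ keeps its owner, and each edge of $M\setminus M_0$ is assigned an end in $Y$. These owners are distinct because $M$ is a matching and $P\cap Y=\varnothing$.

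In move $j$, the arc $a(u_j)$ enters the matching. By Step 3 it does so for the first time, so just before the move it is still owned by $t(u_j)$. At most one edge leaves the matching in this move, and that edge is incident with $t(u_j)$. Assign it to $t(u_j)$, and leave all other owners unchanged. The owners remain distinct and lie in $P\cup Y$. After the last move, this gives (B2) for $R'$. ∎

## 3. Proof of the main results

**Lemma 4.** *Let $R$ be a $P$-buffer and let $C$ be a set of three colors. Suppose that each vertex outside $P$ has one forbidden color in $C$. Then $R$ has a proper edge coloring with colors in $C$ in which no edge receives a color forbidden at one of its ends.*

**Proof.** Let $H$ be a component of $(V,R)$. Suppose it has $n$ vertices and $m$ edges, and that $q$ of its vertices lie outside $P$. Connectedness and (B2) give
$$n-1\le m\le n-q.$$
So $q\le1$, and $H$ contains at most one cycle, where two parallel edges count as a cycle. If $q=1$, then $H$ is a tree.

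We first color the edges of a connected subgraph $H_0$ of $H$.

- If $q=1$, let $H_0$ be the star formed by the vertex outside $P$ and all its edges. By (B1) there are at most two such edges. Give them distinct colors that are not forbidden at this vertex.
- If $q=0$ and $H$ has a cycle, let $H_0$ be that cycle, and color its edges properly from $C$.
- Otherwise, let $H_0$ be a single vertex.

In each case $H$ is obtained from $H_0$ by repeatedly attaching a new vertex by a single edge. Both ends of each new edge lie in $P$. Since $H$ has maximum degree at most three, the new edge is adjacent to at most two edges already colored. Hence some color of $C$ is available for it. ∎

**Proof of Theorem 1.** Put $\ell=k-3\ge\chi'(G)$, and partition $E(G)$ into matchings $E_1,\dots,E_\ell$, some possibly empty. Define
$$Y_i=\varphi^{-1}(i),\qquad P_i=Y_1\cup\dots\cup Y_i,\qquad P_0=R_0=\varnothing.$$

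We construct $P_i$-buffers $R_i$ and matchings $E'_i$ such that $E'_i$ covers no vertex of $Y_i$ and
$$E_1\cup\dots\cup E_i=E'_1\sqcup\dots\sqcup E'_i\sqcup R_i.$$
Suppose this has been done up to $i-1$. Then $R_{i-1}\cap E_i=\varnothing$ and $P_{i-1}\cap Y_i=\varnothing$. Lemma 3, applied to $P_{i-1}$, $Y_i$, $R_{i-1}$ and $E_i$, supplies $E'_i$ and $R_i$.

For each $i\le\ell$, give color $i$ to the edges of $E'_i$. None of these edges has an end $v$ with $\varphi(v)=i$.

It remains to color $R_\ell$. Let $C=\{\ell+1,\ell+2,\ell+3\}$. The vertices $v$ with $\varphi(v)\in C$ are exactly those outside $P_\ell$. Apply Lemma 4 to $R_\ell$, forbidding $\varphi(v)$ at each such vertex. This completes the required edge coloring. ∎

**Proof of Corollary 2.** Greedy coloring gives a proper vertex coloring with at most $\Delta+1\le\chi'+3$ colors. Theorem 1 extends it, so $\chi''\le\chi'+3$.

Vizing's theorem [14] states that $\chi'\le\Delta+1$ for every simple graph, and its proof finds a $(\Delta+1)$-edge-coloring in polynomial time. This gives $\chi''\le\Delta+4$. Starting from that edge coloring, our construction has $\Delta+1$ rounds. Each round two-colors a union of two matchings and makes at most $|V|$ moves. The final coloring in Lemma 4 is greedy. All of this takes deterministic polynomial time. ∎

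Since $\varphi$ need not be proper, Theorem 1 also applies to precolored edges.

**Corollary 5.** *Let $F$ be any matching in a multigraph $G$, and let $k\ge\chi'(G)+3$. Every assignment of colors from $[k]$ to $F$ extends to a proper edge coloring of $G$ with colors in $[k]$.*

**Proof.** For each vertex $v$ covered by $F$, let $\varphi(v)$ be the color of its edge in $F$. Define $\varphi$ arbitrarily elsewhere. Apply Theorem 1 to the multigraph obtained by deleting the edges of $F$. ∎

For simple graphs, Edwards, Girão, van den Heuvel, Kang, Puleo and Sereni [3] conjectured that $\Delta+1$ colors suffice when $F$ is an induced matching. Corollary 5 gives $\Delta+4$ for all matchings.

## 4. The extension theorem is within one color of optimal

The bound $\chi'+3$ in Theorem 1 cannot be replaced by $\chi'+1$. To see this, color the center of the star $K_{1,d}$ with $1$ and its leaves with $2$. The edges then need $d=\chi'$ further colors.

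For simple graphs, the bound $\Delta+4$ for the extension problem is also within one of optimal.

**Proposition 6.** *For every even $d\ge6$, there is a simple $d$-regular graph with a proper vertex 3-coloring that does not extend to a total coloring with colors in $[d+2]$.*

**Proof.** Take $K_{d,d}$ with sides $A$ and $B$. Delete a matching of size $d/2$, and join its $d$ ends to a new vertex $z$. The resulting graph is $d$-regular, with $2d+1$ vertices and $d^2+d/2$ edges. Color $A$ with $1$, $B$ with $2$, and $z$ with $3$.

In any extension, an edge of color $1$ or $2$ must be incident with $z$. So each of these two colors is used on at most one edge. Each of the other $d$ colors is used on a matching, which has at most $d$ edges. At most $d^2+2$ edges can therefore be colored, and $d^2+2<d^2+d/2$. ∎

Let $c$ be the least constant such that, in every simple graph, every proper vertex coloring with colors in $[\Delta+c]$ extends to a total coloring with colors in $[\Delta+c]$. Theorem 1 and Proposition 6 show that $c$ exists and equals $3$ or $4$.

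## References

1. M. Basavaraju, L. S. Chandran, M. C. Francis and A. Naskar, *Weakening total coloring conjecture: Weak TCC and Hadwiger's conjecture on total graphs*, arXiv preprint, 2021.
2. M. Behzad, *Graphs and Their Chromatic Numbers*, Ph.D. thesis, Michigan State University, 1965.
3. K. Edwards, A. Girão, J. van den Heuvel, R. J. Kang, G. J. Puleo and J.-S. Sereni, Extension from precoloured sets of edges, *Electron. J. Combin.* 25 (2018).
4. F. Galvin, The list chromatic index of a bipartite multigraph, *J. Combin. Theory Ser. B* 63 (1995), 153–158.
5. H. R. Hind, An upper bound for the total chromatic number, *Graphs Combin.* 6 (1990), 153–159.
6. H. Hind, M. Molloy and B. Reed, Total coloring with Δ + poly(log Δ) colors, *SIAM J. Comput.* 28 (1998), 816–821.
7. A. V. Kostochka, The total chromatic number of any multigraph with maximum degree five is at most seven, *Discrete Math.* 162 (1996), 199–214.
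8. C. McDiarmid and B. Reed, On total colourings of graphs, *J. Combin. Theory Ser. B* 57 (1993), 122–130.
9. M. Molloy and B. Reed, A bound on the total chromatic number, *Combinatorica* 18 (1998), 241–280.
10. M. Molloy and B. Reed, Near-optimal list colorings, *Random Structures Algorithms* 17 (2000), 376–402.
11. A. Sánchez-Arroyo, A new upper bound for total colourings of graphs, *Discrete Math.* 138 (1995), 375–377.
12. D. P. Sanders and Y. Zhao, On total 9-coloring planar graphs of maximum degree seven, *J. Graph Theory* 31 (1999), 67–73.
13. J. A. Schreib, *The Borowiecki–Broere generalized total coloring conjecture for planar graphs*, arXiv:2610.00091, 2026.
14. V. G. Vizing, On an estimate of the chromatic class of a p-graph, *Diskret. Analiz* 3 (1964), 25–30.
15. V. G. Vizing, Some unsolved problems in graph theory, *Russian Math. Surveys* 23 (1968), 125–141.
16. *Total Coloring Conjecture*, Wolfram MathWorld (entry reporting the 2026 results of Wu and Peng).
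17. E. Zhu, *Total eight-colorings of maximal planar graphs of maximum degree six*, arXiv:2610.32717, 2026.
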